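\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{qtn}[lem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fb}{\mathfrak b}
\newcommand{\dashto}{\dashrightarrow}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Algebraic Stability and Linear Recurrences]{Algebraic Stability and Linear Recurrences\\ for Rational Surface Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a smooth complex projective surface $X$. Composing $f^n$ with $f$ may produce a common factor, and $f$ is algebraically stable when this never happens. We prove that $f$ becomes algebraically stable on some normal surface dominating $X$ if and only if the multiplicities of these common factors satisfy a linear recurrence. A further equivalent condition is that only finitely many points, infinitely near points included, are destabilising. For a map of the plane which contracts a single curve, it follows that a linear recurrence for $\deg(f^n)$ always comes from a stable model. The proof rests on a no wandering domains argument in the space of valuations.
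\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $f : X \dashto X$ be a dominant rational map of a smooth complex projective surface. A \emph{model} is a normal projective surface $Y$ with a birational morphism $Y \to X$. We call $f$ \emph{algebraically stable} on $Y$ if its lift satisfies $(f^n)^* = (f^*)^n$ on numerical divisor classes for every $n$. If such a $Y$ exists, we say that $f$ is \emph{stabilisable over $X$}. This article gives necessary and sufficient conditions for stabilisability which apply to every $f$.

\subsection{Motivation}
Stabilisation has so far been studied one class of maps at a time. Diller and Favre \cite{DF} stabilised all birational maps. Favre \cite{Fav} settled the monomial case and found the first maps with no stable model; see also \cite{JW}. There are results for polynomial maps by Favre and Jonsson \cite{FJ11}, for maps preserving a two-form by Diller and Lin \cite{DL}, and for germs by Gignac and Ruggiero \cite{GR}. DeMarco and Faber \cite{DeF} treated skew products over the identity. In order to allow other base maps, Birkett \cite{Bir23} developed a dynamical theory of skew products on the Berkovich projective line; see also \cite{NZ}. He then showed \cite{Bir24} that a skew product on a ruled surface is stabilisable when the base map has no superattracting cycle, and that it may fail to be otherwise.

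A stable model forces the degrees of the iterates to satisfy a linear recurrence \cite[Corollary 2.2]{DF}. Bellon and Viallet \cite{BV} observed such recurrences experimentally and expected them in general. They can fail \cite{HP,BK,Ngu}, and the growth rate of the degrees can even be transcendental \cite{BDJ}. We ask the converse question: when a recurrence does hold, must a stable model be responsible? To our knowledge this has been answered only within classes, such as monomial maps, where both sides can be computed separately.

\subsection{A Criterion for Stabilisation}
Fix a very ample divisor $H$ on $X$. The \emph{cancellation divisors} of $f$ are
\[ \kappa_n = f^*\big((f^n)^*H\big) - (f^{n+1})^*H, \qquad n \ge 0. \]
They are effective and are supported on the finitely many curves contracted by $f$. They all vanish exactly when $f$ is stable on $X$. If $X = \PP^2$, $H$ is a line, and $F_n$ is a triple of coprime forms defining $f^n$, then $\kappa_n$ is the divisor of the greatest common factor of $F_n \circ F_1$.

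Let $z$ be a point of a smooth model $Z$, regarded as a proper or infinitely near point of $X$. We call $z$ \emph{destabilising} if some iterate $f^n : X \dashto Z$ contracts a curve to $z$, and some iterate $f^m : Z \dashto X$ is indeterminate at $z$. All recurrences below have constant rational coefficients.

\begin{introthm}\label{thm:main}
Let $f$ be a dominant rational self-map of a smooth complex projective surface $X$. The following are equivalent.
\begin{enumerate}
\item[(a)] $f$ is stabilisable over $X$.
\item[(b)] The sequence $(\kappa_n)$ satisfies a linear recurrence.
\item[(c)] Only finitely many proper or infinitely near points of $X$ are destabilising.
\end{enumerate}
\end{introthm}

It is not hard to see that (a) implies (b) and (c); the content of the theorem is the converse. We do not pass to an iterate of $f$. As in \cite{Fav,FJ11,DeF}, the stable model is allowed to be singular. Its singularities are rational, but we do not claim that they can be avoided.

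\subsection{Degree Sequences}
In many cases condition (b) can be read from the degrees alone.

\begin{introcor}\label{cor:plane}
Let $f$ be a dominant rational self-map of $\PP^2$ defined over a field $k \subseteq \C$. Suppose that all the $\kappa_n$ are supported on one curve which is irreducible over $k$; for instance, suppose that $f$ contracts only one curve. Then $\deg(f^n)$ satisfies a linear recurrence if and only if $f$ is stabilisable over $\PP^2$.
\end{introcor}

For an arbitrary map, finitely many degree sequences suffice. Let $X^+$ be the smallest model for which $f : X \dashto X^+$ contracts no curve.

\begin{introcor}\label{cor:mixed}
Regard $f^n$ as a map $X^+ \dashto X$. Then $f$ is stabilisable over $X$ if and only if the intersection numbers $(f^n)^*H \cdot L$ satisfy a linear recurrence for every ample divisor $L$ on $X^+$.
\end{introcor}

For skew products we obtain a criterion with no hypothesis on the base map.

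\begin{introcor}\label{cor:skew}
A dominant skew product $\phi(x,y) = (\phi_1(x), \phi_2(x,y))$ is stabilisable over $\PP^1 \times \PP^1$ if and only if, for each fibre on which $\phi_2$ is constant, the multiplicity of that fibre in $\kappa_n$ satisfies a linear recurrence. If at most one fibre occurs in the $\kappa_n$, it is equivalent that the degree in $x$ of the second coordinate of $\phi^n$ satisfies a linear recurrence.
\end{introcor}

\subsection{Wandering Domains and Traps}
The proof takes place in the union $\T$ of the valuative trees \cite{FJ04} at the points of $X$. The curves of $X$, together with the points of $\T$, are permuted finite-to-one by $f$. A curve on a model which is contracted in $X$ is a divisorial point of $\T$.

\begin{introthm}\label{thm:trap}
Suppose that (b) or (c) holds. Then there is an open set $W \subseteq \T$ with $f(W) \subseteq W$, whose boundary is a finite set of divisorial points, such that the orbit of each contracted curve contains only finitely many points of $\T \setminus W$.
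\end{introthm}

The components of $W$ play the part of the $F$-domains of DeMarco and Faber \cite{DeF}. In \cite{DeF,Bir24} such domains are found using the classification of Fatou components and the no wandering domains theorem of Benedetto \cite{Ben}, which was extended in \cite{Bir23} to skew products of scale factor $1$. Neither tool is available for a general surface map.

Instead, we show that a recurrence imposes linear relations on the base ideals of the iterates, along the orbit of each contracted curve. A descent through infinitely near points brings this orbit back to a finite graph infinitely often. On an edge of the graph the base ideals define concave functions, and the linear relations force them to be affine. This yields an annulus on which every iterate is regular, and $W$ is built from its images. The descent is a two-dimensional relative of the tameness arguments in \cite{Ben}. The pullback formalism of Section \ref{sec:rec} comes from \cite{BFJ}, and the use of monomial forms near irrational valuations comes from \cite{FJ07}.

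\subsection{Organisation}
Section \ref{sec:back} collects the background on models and valuations. Section \ref{sec:rec} proves the easy implications of Theorem \ref{thm:main} and derives the linear relations. Section \ref{sec:wand} studies infinite orbits, and Section \ref{sec:trap} proves Theorems \ref{thm:trap} and \ref{thm:main}. The corollaries are deduced in Section \ref{sec:deg}.

\section{Background}\label{sec:back}

\subsection{Primes and Models}
A \emph{prime} $E$ is an irreducible curve on some model, identified with its strict transforms. Equivalently, it is a divisorial valuation $\ord_E$ of $\C(X)$. We say that $E$ \emph{lies on} $Y$ if its centre on $Y$ is a curve. From now on, \emph{curve} means a prime lying on $X$, and all other primes are \emph{exceptional}. We use two classical facts.

For each finite set $\Gamma$ of exceptional primes there is a unique model $X_\Gamma$ whose exceptional primes are the elements of $\Gamma$. Every model is of this form, has rational singularities, and is $\Q$-factorial \cite{Lip}.

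A smooth point of any model has the local ring of a proper or infinitely near point of $X$. The points of this kind at which a given exceptional prime $E$ is centred form a finite chain, obtained by blowing up the centre of $E$ until $E$ appears \cite{Abh}. We call it the \emph{chain of $E$}.

\subsection{Cells and Annuli}
Let $\T$ be the set of quasi-monomial valuations of $\C(X)$ centred at closed points of $X$, up to scaling. It is a disjoint union of real trees, one for each point of $X$, and we give it the weak tree topology. Its elements are the exceptional primes and the \emph{irrational} valuations. For the following facts see \cite[Chapter 6]{FJ04} and \cite[\S7]{Jon}.

For a closed point $y$ of a model $X_\Gamma$, the \emph{cell} $U(y) \subseteq \T$ is the set of valuations centred at $y$. The cells of $X_\Gamma$ are the connected components of $\T \setminus \Gamma$, and $\partial U(y)$ consists of the primes of $\Gamma$ which pass through $y$. The space $\T$ is Hausdorff, and the cells of all models form a basis of its topology.

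\begin{defn}
A \emph{region} is an open subset of $\T$ whose boundary is a finite set of primes.
\end{defn}

A region $W$ is a union of cells of $X_{\partial W}$. Any union of cells of a single model is a region, and so is any finite union of regions.

Let $z$ be a point of a smooth model. Choose local coordinates $x_1, x_2$ at $z$ such that every exceptional prime through $z$ is an axis. For $0 < t < 1$, let $v_t$ be the monomial valuation with weights $(1-t, t)$. For an interval $J = (t_1, t_2)$ with rational endpoints in $(0,1)$, put
\[ U_J = \{ v \in U(z) : t(v) \in J \}, \qquad \text{where } t(v) = \frac{v(x_2)}{v(x_1) + v(x_2)}. \]
This \emph{annulus} is the cell of the torus-fixed point $z_J$ of a toric modification, and its boundary is $\{v_{t_1}, v_{t_2}\}$. Suppose that one monomial of $h \in \cO_z$ computes $v_t(h)$ for all $t \in J$. Then $h$ is that monomial times a unit at $z_J$. Every irrational valuation is some $v_\tau$ with $\tau \notin \Q$, and the annuli $U_J$ with $\tau \in J$ form a basis of its neighbourhoods.

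\subsection{The Action of a Rational Map}
The formula $(f_*v)(h) = v(h \circ f)$ defines a finite-to-one surjection on primes, and another on irrational valuations. We denote both by $f$. Let $C_1, \dots, C_s$ be the \emph{contracted} curves, that is, the curves whose image is exceptional.

\begin{lem}\label{lem:basic}\leavevmode
\begin{enumerate}
\item[(i)] A dominant rational map $g : Y \dashto Y'$ of normal projective surfaces is regular at $y$ if and only if no prime centred at $y$ is mapped to a prime on $Y'$.
\item[(ii)] All but finitely many points of $\T$ are mapped into $\T$, and $f$ is continuous at those points.
\item[(iii)] Let $Y'$ be a model on which every $f(C_j)$ lies. Then there is a model $Y$ such that $f : Y \to Y'$ is a finite morphism. Moreover, $f(U(y)) = U(f(y))$ for every $y \in Y$.
\item[(iv)] Let $w$ be irrational, and let $O \subseteq \T$ be an open set containing $f^{-1}(w)$. Then $f^{-1}(O') \subseteq O$ for some neighbourhood $O'$ of $w$.
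\end{enumerate}
\end{lem}

\begin{proof}
(i) If $g$ is regular at $y$, then valuations centred at $y$ are mapped to valuations centred at $g(y)$. If not, the normalised graph of $g$ contains a prime over $y$, and it cannot be contracted by both projections.

(ii) Let $Y'$ be a model, and let $\Gamma$ be the set of exceptional primes mapped to primes on $Y'$. It is finite, since these primes lie on any model on which the map to $Y'$ is a morphism. By (i), each cell of $X_\Gamma$ is mapped into a cell of $Y'$. Both claims follow.

(iii) Let $Y$ be the normalisation of $Y'$ in the field extension given by $f$. The primes on $Y$ are the preimages of those on $Y'$, so they include all curves. Hence $Y$ is a model, by (i). In a Galois closure, the Galois group acts transitively on the points over $f(y)$. Therefore every valuation centred at $f(y)$ has an extension centred at $y$.

(iv) Choose $\Gamma$ such that each cell of $X_\Gamma$ meeting $f^{-1}(w)$ lies in $O$. Apply (iii) to a model $Y'$ on which $f(\Gamma)$ and all $f(C_j)$ lie, and let $O'$ be the cell of $Y'$ containing $w$. Then $f^{-1}(O')$ is a union of cells of $Y$, each of which meets $f^{-1}(w)$. Since $Y$ dominates $X_\Gamma$, these cells lie in $O$.
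\end{proof}

\begin{lem}\label{lem:image}
Let $W$ be a region with $f(W) \subseteq \T$. Then $f(W)$ is a region, and
\[ \partial f(W) \subseteq f(\partial W) \cup \{f(C_1), \dots, f(C_s)\}. \]
\end{lem}

\begin{proof}
Let $\Gamma'$ be the set of exceptional primes on the right hand side. Put $Y' = X_{\Gamma'}$ and take $Y$ as in Lemma \ref{lem:basic}(iii). Every prime of $\partial W$ lies on $Y$. So $W$ is made up of cells of $Y$ and of some exceptional primes $F$ on $Y$, and it contains $U(y)$ for every point $y$ of such an $F$.

The image of a cell of $Y$ is a cell of $Y'$. The image of $F$ is a prime $F' \in \Gamma'$, and $f(W)$ contains $U(y')$ for every $y' \in F'$. These cells, together with $F'$, form a cell of $X_{\Gamma' \setminus \{F'\}}$. Hence $f(W)$ is open and its boundary lies in $\Gamma'$.
\end{proof}

\subsection{Algebraic Stability}
Let $D$ be a $\Q$-divisor on a model $Y$. The coefficient of $f^*D$ along a prime $E$ on $Y$ is $(f_*\ord_E)(D)$. This pullback descends to the space $N^1(Y)$ of numerical classes with rational coefficients. The usual geometric criterion \cite{DF} remains valid on singular models.

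\begin{lem}\label{lem:stable}
The map $f$ is stable on $Y$ if and only if no iterate $f^n : Y \dashto Y$ contracts a prime on $Y$ to an indeterminacy point of an iterate $f^m : Y \dashto Y$.
\end{lem}

\begin{proof}
Let $D$ be a general member of a very ample linear system on $Y$. Consider the coefficient of $(f^n)^*(f^m)^*D - (f^{m+n})^*D$ along a prime $E$ on $Y$. It vanishes if $f^n(E)$ lies on $Y$. Otherwise $f^n(E)$ is centred at a point $y$. Since $D$ is general, the coefficient is then $(f^n_*\ord_E)((f^m)^*D)$. This is positive if $f^m$ is indeterminate at $y$, and zero if not. An effective divisor is numerically trivial only if it is zero, and very ample classes span $N^1(Y)$. The lemma follows.
\end{proof}

\section{Recurrences and Base Ideals}\label{sec:rec}

Let $\fb_m \subseteq \cO_X$ be the base ideal of the pullback by $f^m$ of the linear system $|H|$. It has finite cosupport. The map $f^m : Y \dashto X$ is regular at $y$ exactly when $\fb_m \cO_{Y,y}$ is principal. Put $\nu_j = f_*\ord_{C_j}$.

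\begin{defn}
We say that $f$ has \emph{finite rank} if there are $M \ge 1$ and rational numbers $c_{m,i}$ such that
\begin{equation}\label{eq:rank}
v(\fb_m) = \sum_{i=1}^M c_{m,i}\, v(\fb_i) \qquad \text{for all } m \ge 0,
\end{equation}
whenever $v = f^n_*\nu_j$ for some $n \ge 0$ and some $j$.
\end{defn}

\subsection{Total Pullbacks}
We identify a divisor $A$ on a smooth model with its pullbacks to higher models, that is, with the function $v \mapsto v(A)$. Let $A_X$ be its pushforward to $X$, and put $N(A) = A_X - A$. The divisor $N(A)$ is supported on exceptional primes and is linear in $A$. It vanishes when $A$ is numerically trivial.

The \emph{total pullback} $f^\sharp A$ is the divisor on a suitable model given by $v(f^\sharp A) = (f_*v)(A)$. This operation commutes with iteration and preserves numerical triviality. For $D$ on $X$ we have $f^*D = (f^\sharp D)_X$. A curve can occur in $f^\sharp N(A)$ only if it is contracted, so applying $f^\sharp$ to $A = A_X - N(A)$ gives
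\begin{align}
(f^\sharp A)_X &= f^*A_X - \sum_j \nu_j(N(A))\, C_j, \label{eq:trace}\\
N(f^\sharp A) &= N(f^\sharp A_X) + f^\sharp N(A) - \sum_j \nu_j(N(A))\, C_j. \label{eq:cocycle}
\end{align}
Put $A_m = (f^\sharp)^m H$. Then $(A_m)_X = (f^m)^*H$ and $v(N(A_m)) = v(\fb_m)$. Thus \eqref{eq:trace} says that
\begin{equation}\label{eq:kappa}
\kappa_m = \sum_j \nu_j(\fb_m)\, C_j.
\end{equation}

\subsection{The Linear Relations}

\begin{prop}\label{prop:easy}
In Theorem \ref{thm:main}, condition (a) implies both (b) and (c).
\end{prop}

\begin{proof}
Let $f$ be stable on $\pi : Y \to X$. Put $Z_n = \sum_E \ord_E(\fb_n) E$, the sum being over the exceptional primes on $Y$. The pullback of $\pi^*H$ by the $n$th iterate on $Y$ is $\pi^*(f^n)^*H - Z_n$. Its class satisfies a linear recurrence by the Cayley--Hamilton theorem. The exceptional primes span a complement to $\pi^*N^1(X)$ in $N^1(Y)$, and are independent. Hence $(Z_n)$ also satisfies the recurrence.

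By Lemma \ref{lem:stable}, each $f(C_j)$ either lies on $Y$ or is centred at a point of $Y$ where every $\fb_n$ is principal. In both cases $\nu_j(\fb_n) = \nu_j(Z_n)$. Now (b) follows from \eqref{eq:kappa}.

For (c), take a smooth model $Z$ dominating $Y$. Let $z$ be a proper or infinitely near point of $X$ which is not among the finitely many points blown up in $Z \to X$. Then $z$ lies over a point $y \in Y$. If an iterate contracts a curve to $z$, then it contracts that curve to $y$. By Lemma \ref{lem:stable}, all iterates are regular at $y$, and hence at $z$. So $z$ is not destabilising.
\end{proof}

\begin{prop}\label{prop:rank}
If (b) or (c) holds, then $f$ has finite rank.
\end{prop}

\begin{proof}
Assume (c). Choose a smooth model $Z$ in which all destabilising points have been blown up, and define $Z_m = \sum_E \ord_E(\fb_m)E$ on $Z$ as above. A valuation $v = f^n_*\nu_j$ is either a multiple of a prime on $Z$, or is centred at a point of $Z$ where every $\fb_m$ is principal. Hence $v(\fb_m) = v(Z_m)$. The $Z_m$ span a finite dimensional space, which gives \eqref{eq:rank}.

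Assume (b). Since $(f^{m+1})^*H = f^*(f^m)^*H - \kappa_m$, the classes of the divisors $(f^m)^*H$ also satisfy a linear recurrence. Choose one recurrence, with coefficients $p_0, \dots, p_M$ and $p_M \neq 0$, which holds for both sequences at all $m \ge 0$. Put $\xi_m = \sum_i p_i A_{m+i}$. Then $(\xi_m)_X$ is numerically trivial, and $\nu_j(N(\xi_m)) = 0$ for every $j$ by \eqref{eq:kappa}. So \eqref{eq:cocycle} reduces to $N(\xi_{m+1}) = f^\sharp N(\xi_m)$. For $v = f^n_*\nu_j$ we obtain
\[ \sum_i p_i\, v(\fb_{m+i}) = v(N(\xi_m)) = \nu_j(N(\xi_{m+n})) = 0. \]
Thus all the sequences $(v(\fb_m))_m$ satisfy the same recurrence, which gives \eqref{eq:rank}.
\end{proof}

\section{Wandering Primes}\label{sec:wand}

From now until the end of Section \ref{sec:trap} we assume that $f$ has finite rank.

\subsection{Clean Regions}

\begin{defn}
A region $W$ is \emph{clean} if $f^m(W) \subseteq \T$ for all $m \ge 0$. A clean region \emph{absorbs} a prime $F$ if $F$ is periodic, or some iterate of $F$ is a curve, or some iterate of $F$ lies in $\bigcup_{m \ge 0} f^m(W)$.
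\end{defn}

By Lemma \ref{lem:basic}(i), a cell $U(y)$ is clean if and only if every $\fb_m$ is principal at $y$. The aim of this section is the following result.

\begin{prop}\label{prop:return}
Suppose that the orbit of a contracted curve contains infinitely many exceptional primes. Then it meets a clean region $W$ which absorbs every prime of $\partial W$.
\end{prop}

We shall check the last condition with the next lemma.

\begin{lem}\label{lem:absorb}
Let $U$ and $D$ be clean cells with $F \in \partial U$ and $\partial D = \{F\}$. Suppose that $f^k(U)$ meets $D$ for some $k \ge 1$. Then $F$ is absorbed by any clean region containing $U \cup D$.
\end{lem}

\begin{proof}
If $F \in f^k(U)$ we are done. Otherwise the connected set $f^k(U)$ meets $D$ and avoids $\partial D$, so it lies in $D$. By continuity, $f^k(F)$ is a curve or belongs to $D \cup \{F\}$.
\end{proof}

\subsection{Free Points}
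Let $B$ be the finite union of the curves over which some prime is ramified for $f$. For a smooth model $Z$, let $\Delta_Z$ be the union of its exceptional primes and the strict transform of $B$. Fix a smooth model $Y_0$ such that:
\begin{itemize}
\item $\fb_1, \dots, \fb_M$ are locally principal on $Y_0$, so in particular $f : Y_0 \to X$ is a morphism;
\item every $f(C_j)$ lies on $Y_0$;
\item $\Delta_{Y_0}$ has simple normal crossings.
\end{itemize}
The divisor $\Delta_Z$ then has simple normal crossings on every smooth model $Z$ dominating $Y_0$. A point $z$ of such a model is \emph{free} if it lies on exactly one component of $\Delta_Z$, and that component does not lie on $Y_0$.

\begin{lem}\label{lem:pullback}
Let $E$ be an exceptional prime and $z'$ a free point with $f(E) \in U(z')$. Then the component of $f^{-1}(U(z'))$ containing $E$ is $U(z)$ for a point $z$ in the chain of $E$, and $f(U(z)) = U(z')$. If $z$ is equal or infinitely near to a free point, then $z$ is free.
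\end{lem}

\begin{proof}
Let $Z'$ be a smooth model dominating $Y_0$ and containing $z'$, and let $F'$ be the component of $\Delta_{Z'}$ through $z'$. Take the finite morphism $f : Z \to Z'$ of Lemma \ref{lem:basic}(iii), and let $z \in Z$ be the centre of $E$. The component in question is $U(z)$, and it maps onto $U(z')$.

The branch locus of $Z \to Z'$ lies in $\Delta_{Z'}$, so near $z'$ it lies in the smooth germ $F'$. The local fundamental group of the complement of $F'$ is $\mathbb Z$. Hence $Z$ is smooth at $z$, and the map has the form $(x_1, x_2) \mapsto (x_1^e, x_2)$ there. In particular $z$ belongs to the chain of $E$, and exactly one prime through $z$ is mapped to $F'$.

Suppose now that $z$ is equal or infinitely near to a free point, and view it on a smooth model dominating $Y_0$. At least one component of $\Delta$ passes through $z$, and no such component lies on $Y_0$. Since $f : Y_0 \to X$ is a morphism, each of these components is mapped to an exceptional prime. That prime lies on $Z'$ and passes through $z'$, so it is $F'$. Hence there is only one such component, and $z$ is free.
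\end{proof}

The next lemma is the no wandering domains argument. It does not use \eqref{eq:rank}.

\begin{lem}\label{lem:descent}
Let $E_n = f^n(E_0)$ for $n \ge 0$. Suppose that each $E_n$ lies in $D_n = U(y_n)$ for some free point $y_n$. Then there are infinitely many $n$ such that $f^k(D_n) \subseteq D_{n+k}$ for all $k \ge 0$.
\end{lem}

\begin{proof}
For $n \le l$ we define a cell $G_{n,l} \ni E_n$, belonging to a free point, by downward induction on $n$. Put $G_{l,l} = D_l$. Given $G_{n+1,l}$, let $G$ be the component of $f^{-1}(G_{n+1,l})$ containing $E_n$. By Lemma \ref{lem:pullback}, both $G$ and $D_n$ are cells of points in the chain of $E_n$, so they are nested. Let $G_{n,l}$ be the smaller one. It is the cell of a free point, by the last statement of the same lemma. We have
\[ G_{n,l} \subseteq D_n \quad\text{and}\quad f(G_{n,l}) \subseteq G_{n+1,l}, \]
and the second inclusion is an equality whenever $G_{n,l} \neq D_n$.

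Downward induction also gives $G_{n,l+1} \subseteq G_{n,l}$. The chain of $E_n$ is finite, so $G_{n,l}$ equals a fixed cell $G_n$ for all large $l$. These cells satisfy $G_n \subseteq D_n$ and $f(G_n) \subseteq G_{n+1}$. It is therefore enough to show that $G_n = D_n$ for infinitely many $n$.

Fix $n$ and choose $l$ with $G_{n,l} = G_n$. Let $i \ge n$ be the least index with $G_{i,l} = D_i$; it exists because $G_{l,l} = D_l$. Then
\[ D_i = f^{i-n}(G_{n,l}) = f^{i-n}(G_n) \subseteq G_i \subseteq D_i. \]
So $G_i = D_i$, and $i \ge n$.
\end{proof}

\subsection{Concavity on an Edge}

\begin{lem}\label{lem:concave}
Let $z$ be a node of $\Delta_Z$ on a smooth model $Z$ dominating $Y_0$, and take coordinates whose axes are the two branches. Suppose that \eqref{eq:rank} holds for three monomial valuations $v_{t_1}, v_{t_2}, v_{t_3}$ at $z$, with $0 < t_1 < t_2 < t_3 < 1$ rational. Then the annulus $U_{(t_1,t_3)}$ is clean.
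\end{lem}

\begin{proof}
For $i \le M$, the ideal $\fb_i$ is generated at $z$ by a monomial. So the right hand side of \eqref{eq:rank} is an affine function of $t$. The left hand side $v_t(\fb_m)$ is the minimum of the affine functions $v_t(x_1^a x_2^b)$, taken over all monomials occurring in elements of $\fb_m\cO_z$. It is therefore concave. It agrees with an affine function at three points, so it is affine on $[t_1, t_3]$.

A monomial attaining the minimum at $t_2$ must then attain it throughout $[t_1,t_3]$. Put $J = (t_1,t_3)$. At $z_J$, this monomial divides every element of $\fb_m$, and it differs from one of them by a unit. Hence $\fb_m$ is principal at $z_J$, for every $m$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:return}}
The orbit is infinite, so it passes through each contracted curve at most once. After discarding an initial segment, it is a sequence $E_0, E_1, \dots$ of distinct exceptional primes, none of which lies on $Y_0$. Each $\ord_{E_n}$ satisfies \eqref{eq:rank}.

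\smallskip
\noindent\textbf{Case 1: the $E_n$ have infinitely many centres on $Y_0$.}
Suppose first that some centre $y$ lies on no exceptional prime. Then $\fb_1, \dots, \fb_M$ are trivial at $y$, and by \eqref{eq:rank} so is every $\fb_m$. The cell $W = U(y)$ is clean and has empty boundary.

Otherwise, infinitely many distinct centres lie on one exceptional prime $F$ and on no other. Let $y$ be one of them, let $E_n$ be centred at $y$, and let $u$ be a local equation of $F$. Write $\fb_m \cO_{Y_0,y} = u^{\beta_m}\mathfrak c_m$ with $\beta_m = \ord_F(\fb_m)$. The ideal $\mathfrak c_m$ is trivial for $m \le M$, so \eqref{eq:rank} becomes
\[ \ord_{E_n}(\mathfrak c_m) = \ord_{E_n}(u) \Big( \sum_{i=1}^M c_{m,i}\beta_i - \beta_m \Big). \]
For fixed $m$, the left hand side vanishes for all but finitely many $y$. Hence the bracket is zero, and $\mathfrak c_m$ is trivial at all of these points $y$. Their cells are therefore clean, and each has boundary $\{F\}$. Choose $n < n'$ such that $E_n$ and $E_{n'}$ lie in such cells $U$ and $D$. By Lemma \ref{lem:absorb}, $W = U \cup D$ absorbs $F$.

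\smallskip
\noindent\textbf{Case 2: the $E_n$ have finitely many centres on $Y_0$.}
Let $Y_1$ be the blowup of $Y_0$ at these centres, and discard the finitely many terms up to the last one lying on $Y_1$. Starting from $Y_1$, blow up the centre of $E_n$ for as long as it is a node of $\Delta$. There are two possible outcomes.

In the first, $E_n$ appears, and it is then a monomial valuation at a node of $\Delta_{Y_1}$. In the second, the centre becomes a free point $y_n$. Put $D_n = U(y_n)$, and let $F_n$ be the component of $\Delta$ through $y_n$, so that $\partial D_n = \{F_n\}$. Here $F_n$ is either a component of $\Delta_{Y_1}$ or a monomial valuation at one of its nodes.

Suppose that the first outcome occurs infinitely often. Then three of the $E_n$ are monomial at the same node. By Lemma \ref{lem:concave}, the annulus $W$ between the outer two is clean, and it contains the third. Both primes of $\partial W$ belong to the orbit, whose tail lies in $\bigcup_m f^m(W)$. So $W$ absorbs them.

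We may now assume that the second outcome always occurs. Call $n$ \emph{good} if $f^k(D_n) \subseteq D_{n+k}$ for all $k \geq 0$. By Lemma \ref{lem:descent} there are infinitely many good $n$, and $D_n$ is clean for each of them. If $F_n = F_{n'}$ for two good indices $n < n'$, then $W = D_n \cup D_{n'}$ works, by Lemma \ref{lem:absorb}.

Otherwise, infinitely many distinct $F_n$ with $n$ good are monomial at the same node. Choose good indices $n_1 < n_2 < n_3$ such that $F_{n_2}$ lies strictly between $F_{n_1}$ and $F_{n_3}$. For good $n$, each $\fb_m$ is principal at $y_n$, and so is generated by a power of a local equation $u$ of $F_n$. Thus
\[ \ord_{E_n}(\fb_m) = \ord_{E_n}(u)\, \ord_{F_n}(\fb_m) \qquad \text{for all } m, \]
and $\ord_{F_n}$ satisfies \eqref{eq:rank} too. By Lemma \ref{lem:concave}, the annulus $U$ between $F_{n_1}$ and $F_{n_3}$ is clean. It contains $\overline{D_{n_2}} = D_{n_2} \cup \{F_{n_2}\}$.

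Put $W = U \cup D_{n_3}$, so that $\partial W = \{F_{n_1}, F_{n_3}\}$. The set $f^{n_3 - n_2}(U)$ contains $E_{n_3} \in D_{n_3}$, so $W$ absorbs $F_{n_3}$ by Lemma \ref{lem:absorb}. Finally, $f^{n_2 - n_1}(D_{n_1}) \subseteq D_{n_2}$. By continuity, $f^{n_2 - n_1}(F_{n_1})$ is a curve or lies in $\overline{D_{n_2}} \subseteq U$. So $W$ absorbs $F_{n_1}$ as well. \qed

\section{Traps and Stabilisation}\label{sec:trap}

\subsection{An Invariant Open Set}
Apply Proposition \ref{prop:return} to each contracted curve whose orbit contains infinitely many exceptional primes. Let $W_0$ be the union of the resulting regions; it may be empty. Put
\[ \Omega_n = \bigcup_{l=0}^n f^l(W_0), \qquad \Omega = \bigcup_{n \ge 0} \Omega_n. \]
By Lemma \ref{lem:image}, each $\Omega_n$ is a region. So $\Omega$ is an open subset of $\T$, and $f(\Omega) \subseteq \Omega$.

\begin{lem}\label{lem:finite}
The boundary of $\Omega$ is finite.
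\end{lem}

\begin{proof}
Let $\Sigma = \partial W_0 \cup \{C_1, \dots, C_s\}$. We claim that each $F \in \Sigma$ either has finitely many exceptional iterates or has an iterate in $\Omega$. For the $C_j$, this holds by construction. A prime of $\partial W_0$ is absorbed by $W_0$, so we need only consider the case where one of its iterates is a curve. Then either all later iterates are curves, or the orbit passes through some $C_j$. This proves the claim.

By Lemma \ref{lem:image} and induction, every point of $\partial\Omega_n$ is an exceptional prime outside $\Omega_n$ of the form $f^i(F)$, with $F \in \Sigma$ and $0 \le i \le n$. If $f^a(F) \in f^b(W_0)$, then $f^i(F) \in \Omega_n$ whenever $a \le i \le n-b$. So such an $F$ contributes at most $a + b$ points. Hence $\#\partial\Omega_n \le N$ for some $N$ independent of $n$.

Suppose that $\partial\Omega$ contained $N+1$ points, and choose disjoint connected neighbourhoods of them. For large $n$, each neighbourhood meets both $\Omega_n$ and its complement, so it meets $\partial\Omega_n$. This is a contradiction.
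\end{proof}

\subsection{Irrational Boundary Points}
The set $\Omega$ can fail to be a region only because of irrational boundary points. We show that it can be enlarged to contain them.

\begin{lem}\label{lem:irrational}
Let $w \in \partial\Omega$ be irrational. Then $w$ lies in a clean annulus $U$ such that $f^k(U) \subseteq U$ for some $k \ge 1$.
\end{lem}

\begin{proof}
Let $S$ be the finite set of irrational points of $\partial\Omega$. No point of $S$ lies in any $\overline{\Omega_n}$, because $\partial\Omega_n$ consists of primes. Since $\Omega = W_0 \cup f(\Omega)$, we have $S \subseteq \overline{f(\Omega)}$. By Lemma \ref{lem:basic}(iv), each point of $S$ has a preimage in $\overline\Omega$. This preimage is irrational and is not in $\Omega$, so it belongs to $S$. As $S$ is finite, $f$ permutes it. Choose $k \geq 1$ such that $g = f^k$ fixes $w$. Then $w$ is the only preimage of $w$ under $g$ in $\overline\Omega$.

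Write $w = v_\tau$ in coordinates $x_1, x_2$ at a point $z$. Since $\tau$ is irrational, each nonzero $h \in \cO_z$ has a unique monomial computing $v_t(h)$ for all $t$ near $\tau$. So on a small annulus $U_{J_0} \ni w$, each of the functions $x_1 \circ g$ and $x_2 \circ g$ is a Laurent monomial times a unit. By continuity we may also assume that $f^i(U_{J_0}) \subseteq \T$ for $i \le k$, and that $g(U_{J_0}) \subseteq U(z)$. It follows that
\[ t(g(v)) = \mu(t(v)) \qquad \text{for } v \in U_{J_0}, \]
where $\mu$ is a fractional linear function with rational coefficients. It fixes $\tau \notin \Q$, so it is not constant. After doubling $k$ and shrinking $J_0$, we may assume that $\mu'(\tau) > 0$.

Suppose that $\mu'(\tau) > 1$. Apply Lemma \ref{lem:basic}(iv) to $g$ and the open set $U_{J_0} \cup (\T \setminus \overline\Omega)$. For all small intervals $J \ni \tau$ we get $\Omega \cap g^{-1}(U_J) \subseteq U_{J_0}$. Since also $\mu^{-1}(J) \subseteq J$, this gives
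\[ \Omega \cap g^{-1}(U_J) \subseteq U_J. \]
Take $J$ so small that $U_J$ is disjoint from $\Omega_{k-1}$. We have $\Omega_{n+k} = \Omega_{k-1} \cup g(\Omega_n)$, so by induction $U_J$ is disjoint from every $\Omega_n$. This contradicts $w \in \partial\Omega$.

Hence $0 < \mu'(\tau) \le 1$. The Galois conjugate of $\tau$ is a second fixed point of $\mu$ unless $\mu$ is the identity, so $\mu$ is not parabolic. Thus either $\tau$ is attracting or $\mu$ is the identity. In both cases $\mu(J) \subseteq J$ for all small $J \ni \tau$. Then $g(U_J) \subseteq U_J$, and $U_J$ is clean.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm:trap}]
By Proposition \ref{prop:rank}, $f$ has finite rank, so the construction above applies. For each irrational $w \in \partial\Omega$, take $U$ and $k$ from Lemma \ref{lem:irrational} and add the sets $U, f(U), \dots, f^{k-1}(U)$ to $\Omega$. These are finitely many regions, by Lemmas \ref{lem:finite} and \ref{lem:image}. The resulting open set $W$ satisfies $f(W) \subseteq W$. Its boundary is finite and contains no irrational point. The orbit of a contracted curve either contains finitely many exceptional primes, or enters $W_0 \subseteq W$ and then stays in $W$.
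\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:easy}, it remains to deduce (a) from (b) or (c). Take $W$ from Theorem \ref{thm:trap}. Let $\Gamma$ be the union of $\partial W$ and the set of exceptional iterates of contracted curves which lie outside $W$. This is a finite set of primes disjoint from $W$. Put $Y = X_\Gamma$. Then $W$ is a union of cells of $Y$, and it contains no prime on $Y$.

Every prime on $Y$ is mapped either to a prime on $Y$ or into $W$. For curves, and for iterates of contracted curves, this follows from the definition of $\Gamma$. For $F \in \partial W$, continuity shows that $f(F)$ is a curve or lies in $W \cup \partial W$.

Now suppose that $f^n$ contracts a prime on $Y$ to a point $y \in Y$. The image of this prime lies in $W$, so $U(y) \subseteq W$. For every $m$, the set $f^m(U(y))$ lies in $W$ and therefore contains no prime on $Y$. By Lemma \ref{lem:basic}(i), $f^m : Y \dashto Y$ is regular at $y$. By Lemma \ref{lem:stable}, $f$ is algebraically stable on $Y$.
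\end{proof}

\section{Degree Sequences}\label{sec:deg}

\begin{proof}[Proof of Corollary \ref{cor:plane}]
Let $C$ be the given reduced curve, and let $H$ be a line. Each $\kappa_n$ is defined over $k$, so $\kappa_n = a_n C$ for some integer $a_n$. Taking degrees gives
\[ \deg(f^{n+1}) = \deg(f)\deg(f^n) - a_n \deg(C). \]
So $(a_n)$ satisfies a linear recurrence if and only if $(\deg(f^n))$ does. Apply Theorem \ref{thm:main}.
\end{proof}

The hypothesis of Corollary \ref{cor:plane} holds for every dominant polynomial map of $\C^2$, with $C$ the line at infinity. In that case the degrees always satisfy a linear recurrence \cite{FJ11}, so the map itself is stabilisable over $\PP^2$.

\begin{proof}[Proof of Corollary \ref{cor:mixed}]
We have $X^+ = X_\Gamma$ with $\Gamma = \{f(C_1), \dots, f(C_s)\}$. Let $\pi : X^+ \to X$ be the projection. The pullback of $H$ by $f^n : X^+ \dashto X$ is
\[ \pi^*(f^n)^*H - \sum_{F \in \Gamma} \ord_F(\fb_n)\, F. \]
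Ample classes span $N^1(X^+)$, and the intersection form is nondegenerate. So the stated condition holds if and only if the classes of $(f^n)^*H$ on $X$ and all the numbers $\ord_F(\fb_n)$ satisfy linear recurrences. By \eqref{eq:kappa}, the recurrences for the $\ord_F(\fb_n)$ are equivalent to (b). They imply a recurrence for the classes, as in the proof of Proposition \ref{prop:rank}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:skew}]
The curves contracted by $\phi$ are the fibres on which $\phi_2$ is constant. So the first statement is the equivalence of (a) and (b).

For the second, let $H$ have bidegree $(1,1)$. The first coordinate of $\phi^n$ is a morphism to $\PP^1$, so only the second coordinate contributes to $\kappa_n$. That coordinate has bidegree $(h_n, d^n)$, where $d$ is the degree of $\phi_2$ in $y$. If $\kappa_n$ is $a_n$ times a fixed fibre, then
\[ h_{n+1} = \deg(\phi_1)\, h_n + d^n h_1 - a_n. \]
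Hence $(a_n)$ satisfies a linear recurrence if and only if $(h_n)$ does.
\end{proof}

For a general map of $\PP^2$, the degree sequence records only the sums $\sum_j \nu_j(\fb_n)\deg(C_j)$. We have not ruled out that several non-recurrent summands add up to a recurrent sequence. By Theorem \ref{thm:main}, this is the only way in which the answer to the following question could be negative.

\begin{qtn}
Does Corollary \ref{cor:plane} hold with no hypothesis on the support of the $\kappa_n$?
\end{qtn}

\end{document}
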